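# The Fourier extension conjecture for the hyperbolic hyperboloid in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fourier extension estimates for compact pieces of the one-sheeted hyperboloid and the hyperbolic paraboloid in $\mathbb R^3$ in the full conjectured range $q>3$. The best previous range was $q>22/7$. The proof deduces the hyperbolic case from the recent local smoothing theorem for the elliptic Schrödinger equation.

## 1. Introduction

Write $e(z)=e^{2\pi iz}$ and $\Omega=\{\xi\in\mathbb R^2:|\xi|\le 1/2\}$. For $0<r\le1$ put
$$\phi_r(\xi)=r^{-2}\Big(\sqrt{1+r^2(\xi_1^2-\xi_2^2)}-1\Big),\qquad \phi_0(\xi)=\tfrac12(\xi_1^2-\xi_2^2),$$
$$\mathcal E_rf(t,x)=\int_\Omega e(t\phi_r(\xi)+x\cdot\xi)f(\xi)\,d\xi .$$
Thus $r=1$ gives the hyperbolic hyperboloid and $r=0$ the hyperbolic paraboloid. The restriction conjecture predicts that $\mathcal E_r:L^p\to L^q$ for $q>3$ and $p\ge(q/2)'$.

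**Previous results.** Bruce [B] proved this, uniformly in $r$, for $q>13/4$ and $p>(q/2)'$, following Cho–Lee [CL] and Kim [K] for $r=0$. General negatively curved surfaces were treated in [BMV, GO]. Building on Wang–Wu [WW], Demeter and Wu [DW] reached $q>22/7$ for the hyperbolic paraboloid. Guo, Liu and Xi [GLX] obtained $q>22/7$, $p>(q/2)'$ for all smooth negatively curved surfaces. Craig and Stovall [CS] added the line $p=(q/2)'$ for a class containing the analytic ones. To my knowledge, $22/7$ is the best exponent known for any negatively curved surface.

For *positively* curved surfaces, OpenAI [O1, O2] recently obtained $q>3$. Those results assume a definite second fundamental form.

**New results.**

**Theorem 1.** *If $q>3$ and $p>(q/2)'$, then $\mathcal E_r:L^p(\Omega)\to L^q(\mathbb R^3)$ is bounded uniformly in $r\in[0,1]$. Moreover, $\|\mathcal E_rf\|_{L^3(B_R)}\le C_\varepsilon R^\varepsilon\|f\|_3$ for all $\varepsilon>0$, $R\ge1$ and $r\in[0,1]$.*

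**Theorem 2.** *For every $\varepsilon>0$,*
$$\|e^{it(\partial_1^2-\partial_2^2)}f\|_{L^3(\mathbb R^2\times[0,1])}\le C_\varepsilon\|f\|_{W^{\varepsilon,3}(\mathbb R^2)} .$$

Known conditional theorems then give the following.

**Corollary 3.** *(a) For $q<\infty$, the extension operator of a compact piece (with nonempty interior) of a one-sheeted hyperboloid or hyperbolic paraboloid maps $L^p$ to $L^q$ if and only if $q>3$ and $p\ge(q/2)'$.*

*(b) The extension operator of the entire one-sheeted hyperboloid, with Lorentz-invariant measure, maps $L^p$ to $L^q$ when $q\le10/3$, $(q/2)'\le p\le q$ and $1/p>12/q-7/2$.*

The proofs use four theorems quoted in Section 2. Two of them, (A) and (B), come from the recent preprints [O2, O3]. I use their statements and do not reprove them. The argument does not treat general negatively curved surfaces.

**Method.** We study how fast the density $|u|^2$ of a hyperbolic Schrödinger wave can concentrate between two scales, and show that the optimal growth exponent is zero. If the wave packets overlap little, bilinear refined decoupling and convexity of the exponent give a gain. If they overlap heavily, they cluster in planks. Either these planks cross, and a counting argument gives a gain, or they are locally parallel. In the last case we reverse the dispersion along the planks and apply the elliptic theorem.

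Several ideas are borrowed. Estimates between two scales are in the spirit of [GWZh, O1]. The greedy decomposition by density follows [WZ, O2]. The reversal of dispersion is the measure-and-prepare phase conjugation of quantum optics [CI], applied in one variable. We also use the broad–narrow method [BG, DW], the high–low method [GSW], and a Pramanik–Seeger iteration [PS].

## 2. Notation and quoted results

In Sections 2–5, $p$ denotes an exponent in $[1,3/2]$. The parameters $N,K,k\ge1$ are powers of two, and $N$ is large. We write $X\lessapprox Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. Replacing $N$ by a fixed power of $N$ is therefore harmless. The *spectrum* of a function is the support of its Fourier transform. Initial data lie in $L^2(\mathbb R^2)$. Put
$$\square_N=[-N,N]^2,\qquad U_t=e(tD_1D_2),\qquad V_t=e(t|D|^2/2),\qquad D=\nabla/2\pi i.$$

For $s=(s_1,s_2)$, let $A_sf(x)$ be the average of $|f|^2$ over $x+[-s_1,s_1]\times[-s_2,s_2]$. Write $A_\rho=A_{(\rho,\rho)}$ and $A=A_1$. Define
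$$\mathcal D(K)=\{(2^i,2^j):i,j\in\mathbb Z_{\ge0},\ 2^{i+j}=K\},\qquad \mathcal N_K(f)=\mathcal N_{K,p}(f)=\sum_{s\in\mathcal D(K)}\int(A_sf)^p .$$
Let $w(x)=\prod_i(1+|x_i|)^{-10}$ and $w_s(x)=(s_1s_2)^{-1}w(x_1/s_1,x_2/s_2)$. We use the following standard facts.

- **(F1)** The map $f\mapsto\|A_sf\|_p^{1/2}$ is a translation-invariant norm bounded by $\|f\|_{2p}$. Also $\||f|^2*w_s\|_p\sim\|A_sf\|_p$, and $\|A_{s'}f\|_p\lesssim\|A_sf\|_p$ if $s_i'\gtrsim s_i$ for $i=1,2$.
- **(F2)** If $f$ has spectrum in an axis-parallel $O(s_1^{-1})\times O(s_2^{-1})$ rectangle, then $|f|^2\lesssim|f|^2*w_s$.
- **(F3)** If the $f_j$ have spectra in bounded dilates of distinct rectangles of an $s_1^{-1}\times s_2^{-1}$ grid, then $A_s(\sum f_j)\lesssim\sum|f_j|^2*w_s$. If the $\chi_j$ are the grid translates of a bump adapted to one such rectangle, then $\sum|\chi_j(D)f|^2\lesssim|f|^2*w_s$.
- **(F4)** Bounds for a linear operator between norms built from $\int|f|^{2p}$ or $\int(A_sf)^p$ extend to Hilbert-valued functions. This follows from the Khintchine and Minkowski inequalities.

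Here are the four quoted theorems.

**(A) Elliptic local smoothing** [O2, Corollary 1.2]. *For $3<q<\infty$ and $s>2-6/q$, one has $\|e^{it\Delta}f\|_{L^q(\mathbb R^2\times[0,1])}\lesssim\|f\|_{W^{s,q}}$.*

Interpolating with $L^2$ and letting $q\downarrow3$, we get, for $f$ with spectrum in $\square_N$,
$$\int_{-1}^1\!\int|V_tf|^{2p}\lessapprox\int|f|^{2p}.\tag{2.1}$$

**(B) Kakeya maximal theorem** [O3, Theorem 1.1]. *The maximal average over unit tubes of radius $\delta$ with a given direction maps $L^3(\mathbb R^3)$ to $L^3(S^2)$ with norm $O_\varepsilon(\delta^{-\varepsilon})$.*

**(C) The Wang–Zahl theorem** [WZ, GWZa]. *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a family of $\delta$-tubes in the unit ball of $\mathbb R^3$, with $\sum_{T\subset W}|T|\le\delta^{-\eta}|W|$ for every convex $W$. If $Y(T)\subset T$ and $\sum|Y(T)|\ge\delta^\eta\sum|T|$, then $|\bigcup Y(T)|\ge\delta^\varepsilon\sum|T|$.*

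A *wave packet at scale $R$* for a surface has spectrum within $O(R^{-1})$ of an $R^{-1/2}$-cap. It decays rapidly away from an $R^{1/2}\times R^{1/2}\times R$ tube normal to that cap.

**(D) Refined decoupling** [GIOW, Theorem 4.2], [DW, Theorem 1.10]. *For $j=1,2$, let $F_j=\sum_{T\in\mathbb T_j}F_T$ be a sum of wave packets at scale $R$ of comparable amplitude. Let $Y$ be a union of $R^{1/2}$-cubes in an $R$-ball, each within $R^{1/2+\delta}$ of at most $M_j$ tubes of $\mathbb T_j$. Then, with $C$ absolute,*
$$\int_Y|F_1F_2|^2\lesssim_\delta R^{C\delta}\prod_{j=1}^2\Big(M_j\sum_{T\in\mathbb T_j}\|F_T\|_4^4\Big)^{1/2}.$$
*This holds for the truncated elliptic paraboloid. It also holds for the graph of $\xi_1\xi_2$, provided the two spectra lie over squares separated by $\sim1$ in each coordinate.*

## 3. Preliminaries

A *$K$-atom of mass $m$* is a function $f$ with $\|f\|_2^2\le m$ and $A_sf\le1$ for every $s\in\mathcal D(K)$, where $1\le m\le N^6$. If $K\le N$, such an atom satisfies $\mathcal N_{K,p}(f)\lessapprox m$ for every $p$.

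**Lemma 3.1.** *Let $1\le n,K\le N$ and $B\ge1$. Let $W$ be $U$ or $V$, and let $\|f\|_*^{2p}$ be either*
$$\frac1K\int_{-K}^K\!\int|W_tf|^{2p}\qquad\text{or}\qquad\frac1K\int_{-K}^K\!\int(AW_tf)^p .$$
*Suppose $\|f\|_*^{2p}\le Bm$ for all $K$-atoms of mass $m$ with spectrum in $\square_{2n}$. Then $\|f\|_*^{2p}\lessapprox B\,\mathcal N_K(f)$ for all $f$ with spectrum in $\square_n$.*

*Proof.* Let $\Pi$ be a smooth Fourier cutoff equal to $1$ on $\square_n$ and supported in $\square_{2n}$. For $|t|\le K$ and $|x|\ge CN^2$, the kernel of $W_t\Pi$ is $O_M(|x|^{-M})$. Hence, summing over dyadic squares $Q$ of side $N^3$,
$$\|f\|_*^{2p}\lesssim\sum_Q\big(\|\Pi(f1_Q)\|_*^{2p}+N^{-100}\|f1_Q\|_2^{2p}\big).$$
We have $\|f1_Q\|_2^{2p}\lesssim N^3\mathcal N_K(f1_Q)$ and $\sum_Q\mathcal N_K(f1_Q)\le\mathcal N_K(f)$. So it suffices to treat a single $g=f1_Q$.

Let $E_s$ be the conditional expectation of $|g|^2$ on dyadic $s_1\times s_2$ rectangles, and let $M=\max_{s\in\mathcal D(K)}E_s$. Normalize so that $\max M=1$. Then $\mathcal N_K(g)\gtrsim1$. Put $g_\lambda=g1_{\{\lambda/2<M\le\lambda\}}$ for dyadic $\lambda\in(N^{-6},1]$, and $g_\lambda=g1_{\{M\le\lambda\}}$ for $\lambda=N^{-6}$.

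On any of these dyadic rectangles that meets $\{M\le\lambda\}$, the average of $|g|^2$ is at most $\lambda$. So $A_sg_\lambda\lesssim\lambda$. Thus a constant multiple of $\lambda^{-1/2}\Pi g_\lambda$ is an atom of mass $m_\lambda=\max(1,\|g_\lambda\|_2^2/\lambda)\le N^6$. Finally,
$$\lambda^pm_\lambda\lesssim1+\int|g|^2M^{p-1}\le1+\sum_s\int E_s^p\lesssim\mathcal N_K(g).$$
Apply the triangle inequality to the $O(\log N)$ pieces. ∎

Below, $\Pi$ always denotes a smooth cutoff of this kind, equal to $1$ on the square containing the spectrum under consideration.

**Wave packets.** Fix $\varphi$ with $\hat\varphi\in C_c^\infty(\square_1)$ such that the functions $e(\xi\cdot x)\varphi(x-y)$, with $y\in\frac12\mathbb Z^2$ and $\xi\in\mathbb Z^2$, form a Parseval frame. Index them as $\varphi_z$, where $z=(y,v)\in\Lambda=\frac12\mathbb Z^2\times\mathbb Z^2$ and $v=-(\xi_2,\xi_1)$. Then $|U_t\varphi_z(x)|=|U_t\varphi(x-y-tv)|$. The same holds for $V_t$ with $v=-\xi$.

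By (F3) and Cauchy–Schwarz, for $|t|\le1$,
$$\sum_v|\langle f,\varphi_{y,v}\rangle|^2\lesssim(|f|^2*w)(y),\qquad AU_t\Big(\sum c_z\varphi_z\Big)(x)\lesssim\sum|c_z|^2w(x-y-tv).\tag{3.1}$$
For any $t$, $Z\subset\Lambda$ and $X\subset\mathbb R^2$, Bessel's inequality gives
$$\sum_{z\in Z}|\langle f,\varphi_z\rangle|^2\le2\int_X|U_tf|^2+2\|f\|_2^2\sum_{z\in Z}\int_{X^c}|U_t\varphi_z|^2.\tag{3.2}$$

**Lemma 3.2.** *Let $0<\delta<1/100$, let $R$ be large, and put $\rho=R^{1/2+4\delta}$. Let $f$ have spectrum in $\square_2$, and let $S\ge R^{-100}\|f\|_2^2$. Assume one of the following.*

*(a) $W=V$ and $f_1=f_2=f$.*

*(b) $W=U$ and $f_j=\chi_j(D)f$. Here the $\chi_j$ are bumps adapted to squares of side $2/K_0$, separated by at least $1/K_0$ in each coordinate, and $K_0\le R^\delta$.*

*Then, with $X=\{(x,t):|t|\le R,\ A_\rho W_tf(x)\le S\}$ and $C$ absolute,*
$$\int_X|W_tf_1\,W_tf_2|^2\lesssim_\delta R^{1+C\delta}S\|f\|_2^2 .$$

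*Proof.* In case (b), the kernels of $\chi_j(D)$ have bounded mass and decay rapidly beyond distance $K_0$. So $A_{\rho/2}U_tf_j\lesssim S$ on $X$. This persists if each $\chi_j$ is split into $O(1)$ smaller bumps.

Let $d_1,d_2\ge1/K_0$ be the two separations. A Galilean transformation and the dilation $(x_1,x_2,t)\mapsto(d_1x_1,d_2x_2,d_1d_2t)$ preserve the equation and make both separations $\sim1$, at a cost of $R^{O(\delta)}$. So in both cases we may assume that (D) applies and that $A_{R^{1/2+2\delta}}W_tf_j\lesssim R^{C\delta}S$ on $X$.

Expand $f_j$ in the frame dilated by $R^{1/2}$, with coefficients $c_T$. After multiplication by a band-limited time cutoff at scale $R$, the evolved terms are wave packets $F_T$. Those with $|c_T|\le R^{-1000}\|f\|_2$ sum to $O(R^{-999}\|f\|_2)$ pointwise and can be discarded. Sort the others into $O(\log R)$ classes on which $|c_T|^2\sim hR$. In each class,
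$$\sum\|F_T\|_4^4\lesssim hR\sum|c_T|^2.$$

Suppose an $R^{1/2}$-cube contains $(x,t)\in X$. Apply the dilated form of (3.2) at time $t$ to the square $x+\square_{R^{1/2+2\delta}}$. It shows that the number $M$ of tubes of the class within $R^{1/2+\delta}$ of the cube satisfies $Mh\lesssim R^{C\delta}S$.

Now apply (D) to each pair of classes on each ball of a boundedly overlapping cover by $R$-balls. Each tube is near $O(1)$ balls, so Cauchy–Schwarz sums the resulting bounds. ∎

## 4. Consequences of the elliptic theorem

**Lemma 4.1.** *(a) If $f$ has spectrum in $\square_N$, then $\int_{-1}^1\int(AV_tf)^p\lessapprox\int(Af)^p$.*

*(b) If $\Phi_t=\sum_j1_{B(y_j+tv_j,1)}$ is a finite sum with $|v_j|\lesssim N$, then $\int_{-1}^1\int\Phi_t^p\lessapprox\int\Phi_0^p$.*

*Proof.* Use the $\ell^2$-valued form of (2.1). For (a), apply it to the pieces of $f$ in a smooth partition of frequency space into unit squares, and use (F3) and (F1).

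For (b), apply it to the functions $e(-v_j\cdot x)\psi(x-y_j)$, where $\hat\psi\ge0$ is a bump supported very near $0$. Then $|V_t\psi|\gtrsim1$ on $B(0,1)$ for $|t|\le1$, and $\sum_j|\psi(\cdot-y_j)|^2\lesssim\Phi_0*w$. ∎

Next we strengthen (2.1) by replacing $|f|^2$ with its local average.

**Proposition 4.2.** *If $1<p<3/2$ and $f$ has spectrum in $\square_N$, then $\int_{-1}^1\int|V_tf|^{2p}\lessapprox\int(Af)^p$.*

*Proof.* Let $\beta\ge0$ be the least exponent for which this holds with an extra factor $N^\beta$. It is finite by (2.1) and (F2). Fix $\sigma>0$ and $0<\delta\ll\sigma$.

Let $f$ be a $1$-atom of mass $m$ with spectrum in $\square_{2N}$. Put $u(t)=V_tf$ and $G=\max(1,A_{N^{8\delta}}u)\le m$. Double integrals are over $\mathbb R^2\times[-1,1]$. Lemma 3.2(a), rescaled with $R=N^2$, gives $\iint_{\{G\le S\}}|u|^4\lesssim N^{C\delta}Sm$ for $S\ge1$. Hence $\iint|u|^4/G\lessapprox N^{C\delta}m$.

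Write $u=g+b$ with $b=u1_{\{|u|^2>N^\sigma G\}}$. By Lemma 4.1(a) and (F1),
$$\iint|g|^{2p}\le N^{2\sigma}\iint\big(|u|^2+(A_{N^{8\delta}}u)^p\big)\lessapprox N^{2\sigma}m .$$
Also $\iint Ab=\iint|b|^2\lessapprox N^{-\sigma/2}m$, while $\iint(Ab)^{3/2}\le\iint(Au)^{3/2}\lessapprox m$. Hölder's inequality gives
$$\iint(Ab)^p\lessapprox N^{-(3-2p)\sigma/2}m .$$

Let $I$ be $[-1,0]$ or $[0,1]$. For $t,t_0\in I$ we have $u(t)=V_{t-t_0}\Pi g(t_0)+V_{t-t_0}\Pi b(t_0)$. Apply (2.1) to the first term and the definition of $\beta$ to the second. Averaging in $t_0$ yields
$$\iint|u|^{2p}\lessapprox\big(N^{2\sigma}+N^{\beta-(3-2p)\sigma/2}\big)m .$$
By Lemma 3.1 and the minimality of $\beta$, we get $\beta\le2\sigma$. Hence $\beta=0$. ∎

The next proposition passes from the elliptic equation to the hyperbolic one.

**Proposition 4.3.** *Let $1<p<3/2$ and $k\le N$. Let $\Theta$ be a centered $k\times1$ rectangle of any orientation. If $f$ has spectrum in $\square_N$, then*
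$$\frac1k\int_{-k}^k\!\int\big(|U_tf|^2*k^{-1}1_\Theta\big)^p\lessapprox\mathcal N_k(f).$$

*Proof.* Let $S_t=e(tD^2/2)$ on $\mathbb R$. In the coordinates $y_1=(x_1+x_2)/\sqrt2$ and $y_2=(x_1-x_2)/\sqrt2$, we have $V_t=S_t\otimes S_t$ and $U_t=S_t\otimes S_{-t}$.

Take $\psi$ on $\mathbb R$ with $\|\psi\|_2=1$, where $\hat\psi\ge0$ is a bump supported very near $0$. For $a,b\in\mathbb R$, put
$$\psi_{a,b}(y)=e(by)\psi(y-a),\qquad F_{a,b}(y_1,y_2)=\langle f(y_1,\cdot),\psi_{a,b}\rangle\,\overline{\psi_{a,b}(y_2)} .$$
Each $F_{a,b}$ has spectrum in $\square_{CN}$, since it vanishes unless $|b|\lesssim N$. As $S_t\bar h=\overline{S_{-t}h}$ and $S_{-t}$ is unitary,
$$V_tF_{a,b}(y)=\langle U_tf(y_1,\cdot),S_{-t}\psi_{a,b}\rangle\,\overline{S_{-t}\psi_{a,b}(y_2)} .$$
Up to a unimodular constant, $S_{-t}\psi_{a,b}$ equals $(S_{-t}\psi)_{a+tb,b}$. Change variables from $a$ to $a+tb$ and use Plancherel in $b$. This gives the exact identity
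$$\iint|V_tF_{a,b}(y)|^2\,da\,db=\int|U_tf(y_1,y_2+\ell)|^2\,\Psi_t(\ell)\,d\ell,$$
where $\Psi_t(\ell)=\int|S_{-t}\psi(a+\ell)|^2|S_{-t}\psi(a)|^2\,da$.

Each $\Psi_t$ is a probability density, and $\Psi_t\gtrsim1$ on $[-2,2]$ for $|t|\le1$. At $t=0$ the identity shows that $\|\iint AF_{a,b}\,da\,db\|_p\le\|Af\|_p$. So the $L^2(da\,db)$-valued form of Proposition 4.2 gives
$$\int_{-1}^1\!\int\Big(\int_{-1}^1|U_tf(x+\ell(1,-1))|^2d\ell\Big)^p\lessapprox\int(Af)^p .$$

Now use the symmetries $(x_1,x_2,t)\mapsto(s_1x_1,\pm s_2x_2,\pm kt)$, where $s_1,s_2\ge1$ are real and $s_1s_2=k$. They give the desired estimate with $k^{-1}1_\Theta$ replaced by the normalized length measure $\varsigma$ on the segment $[-1,1]\cdot(s_1,\pm s_2)$. Here we use $\int(A_sf)^p\lesssim\mathcal N_k(f)$.

Some such segment lies in $C\Theta$. If the slope of $\Theta$ has modulus in $[1/k,k]$, take the parallel segment. Otherwise take $s=(k,1)$ or $(1,k)$. Thus $1_\Theta\le1_{C'\Theta}*\varsigma$, and Young's inequality finishes the proof. ∎

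For $z=(y,v)\in\Lambda$, let $T_z=\{(x,t):0\le t\le1,\ |x-y-tv|\le1\}$. A *box* is a set $(y_0+E)\times(v_0+E)$, where $E\subset\mathbb R^2$ is a centered rectangle of any orientation with dyadic side lengths at least $1$.

**Lemma 4.4.** *Let $\mu\ge1$, and let $Z\subset\Lambda$ be finite with all $|v|\lesssim N$. If every box contains at most $\mu|E|$ points of $Z$, then*
$$\int\Big(\sum_{z\in Z}1_{T_z}\Big)^p\lessapprox\mu^{p-1}\#Z.$$

*Proof.* By bounded overlap, we may assume that all $y$ lie in one square of side $N$. We may then assume $\mu\lesssim N^4$.

Color $Z$ randomly with $\lceil\mu\rceil$ colors. Up to bounded dilation, only $N^{O(1)}$ boxes need to be tested. By Chernoff's bound, some coloring has $O(|E|\log N)$ points of each color in each box. By the triangle and Hölder inequalities, it suffices to prove the bound $\lessapprox\#Z$ when $Z$ is a subset of one color class.

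Let $W$ be the convex hull of some of the tubes, with sections $W_0,W_1$ at times $0,1$. Its sections at times in $[1/3,2/3]$ contain translates of $(W_0+W_1)/3$. So the parameters of these tubes lie in a box with $|E|\lesssim|W_0+W_1|\lesssim|W|$. Thus every convex $W$ contains $O(|W|\log N)$ tubes.

After an affine rescaling, each $T_z$ lies in a $\delta$-tube of comparable volume, with $\delta\sim1/N$. Hence (C) applies. The set $Y=\{\sum1_{T_z}>N^{2\varepsilon}\}$ has measure $\lesssim N^{-2\varepsilon}\#Z$. So (C) forces $\sum|T_z\cap Y|\le\frac12\sum|T_z|$ for large $N$.

At some time $t_0$, therefore, at least a third of the discs $B(y+t_0v,1)$ have at least a quarter of their area outside $Y$. These discs have overlap $O(N^{2\varepsilon})$ everywhere, as one sees by integrating over a disc of radius $2$ with $Y$ removed. Lemma 4.1(b), started at time $t_0$, bounds the integral for these tubes by $\lessapprox N^{\varepsilon}\#Z$. Remove them and repeat $O(\log N)$ times. ∎

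## 5. The propagation theorem

**Theorem 5.1.** *If $1\le p\le3/2$, $K\le N$, and $f$ has spectrum in $\square_N$, then*
$$\frac1K\int_{-K}^K\!\int(AU_tf)^p\lessapprox\mathcal N_{K,p}(f).$$

For $1\le p<3/2$, let $\alpha(p)\ge0$ be the least exponent for which this holds with an extra factor $K^{\alpha(p)}$. The infimum is attained because $K\le N$. Conservation of mass gives $\alpha(1)=0$, and Proposition 4.3 gives $\alpha(p)\le p$. Hölder's inequality for atoms and Lemma 3.1 show that $\alpha$ is convex.

By anisotropic scaling, for $k\le K$ and $s\in\mathcal D(k)$,
$$\frac1K\int_{-K}^K\!\int(A_sU_tf)^p\lessapprox(K/k)^{\alpha(p)}\sum_{s'\in\mathcal D(K),\ s_i'\ge s_i}\int(A_{s'}f)^p.\tag{5.1}$$

### 5.1. A gain for bounded frequencies

**Proposition 5.2.** *Suppose $\alpha$ is differentiable at $p\in(1,3/2)$ and $\alpha(p)>0$. Then there is $c>0$ such that, for all $K$ and all $f$ with spectrum in a translate of $\square_1$,*
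$$\frac1K\int_{-K}^K\!\int|U_tf|^{2p}\lesssim K^{\alpha(p)-c}\,\mathcal N_K(f).$$

*Proof.* Take $N=K$. By Galilean invariance and Lemma 3.1, it suffices to obtain a power saving when $f$ is a $K$-atom of mass $m$ with spectrum in $\square_2$.

Write $u(t)=U_tf$, $\alpha=\alpha(p)$, $\gamma=\alpha'(p)>0$ and $\sigma=\alpha/8$. Choose $\tau>0$ so that $p\pm\tau\in(1,3/2)$ and
$$\alpha(p\pm\tau)\le\alpha\pm\tau\gamma+\tau\sigma/2.\tag{5.2}$$
For small $\delta>0$, let $K_0$ be the largest power of two not exceeding $K^\delta$. Put
$$H=K^{\gamma-\sigma},\qquad S=K^{\gamma/2+\sigma},\qquad\rho=K^{1/2+4\delta}.$$

Take a smooth partition of unity $\sum_i\chi(\cdot-i)=1$ with $\chi$ supported in $[-1,1]$. Let $u_{ij}=\chi(K_0D_1-i)\chi(K_0D_2-j)u$, with row and column sums $u_{i\cdot}$ and $u_{\cdot j}$. At each point, apply inclusion–exclusion to the five rows and five columns nearest the largest $|u_{ij}|$. This gives
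$$|u|\lesssim\max|u_{i\cdot}|+\max|u_{\cdot j}|+\max|u_{ij}|+K_0^2\max_{|i-i'|,|j-j'|\ge3}|u_{ij}u_{i'j'}|^{1/2}.$$
Call a point *broad* if the last term is the largest. We bound $K^{-1}\int|u|^{2p}$ on four regions that cover $\mathbb R^2\times[-K,K]$.

*Region 1: points that are not broad.* Apply (F2) and (5.1) to $u_{i\cdot}$ with $s=(K_0,1)$. Only $s'$ with $s_1'\ge K_0$ occur, so (F3) lets us sum in $i$. Treat $u_{\cdot j}$ and $u_{ij}$ in the same way, with $s=(1,K_0)$ and $s=(K_0,K_0)$. The contribution is $\lessapprox(K/K_0)^\alpha m$.

*Region 2: $|u|^2\le H$.* By (F2) and (5.2), the contribution is
$$\lessapprox H^\tau K^{\alpha(p-\tau)}m\le K^{\alpha-\tau\sigma/2}m .$$

*Region 3: broad points with $|u|^2>H$ and $A_\rho u\le S$.* Here $|u|^{2p}\le H^{p-2}|u|^4$. By Lemma 3.2(b), the contribution is
$$\lesssim K^{C\delta}H^{p-2}Sm\le K^{(p-3/2)\gamma+2\sigma+C\delta}m\le K^{\alpha/2}m,$$
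provided $\delta$ is small.

*Region 4: $A_\rho u>S$.* This region has measure $O(Km)$. Choose $k\sim K^{1/2}$, and partition $[-K,K]$ into intervals $I$ of length $k$. For $t_0\in I$, let $Z=\{x:A_{10\rho}u(t_0)(x)\ge c_0S\}$, where $c_0$ is a small absolute constant.

For $t\in I$, the operator $U_{t-t_0}\Pi$ is bounded on $L^2$, and its kernel decays rapidly beyond distance $Ck\ll\rho$. So if $(x,t)$ is in Region 4, then $A_{2\rho}u(t_0)(x)\gtrsim S$. Hence $x+\square_\rho\subset Z$, and
$$u(x,t)=U_{t-t_0}\Pi(1_Zu(t_0))(x)+O(K^{-100}).$$
By (F2) and the definition of $\alpha$, the integral of $|u|^{2p}$ over the part of Region 4 with $t\in I$ is $\lessapprox k^{1+\alpha}\mathcal N_{k,p}(1_Zu(t_0))+1$.

For $s\in\mathcal D(k)$, the function $A_s(1_Zu(t_0))$ is supported in $Z'=Z+\square_k$. On $Z'$ we have $A_{11\rho}u(t_0)\gtrsim S$. By Chebyshev's inequality and (F1),
$$|Z'|\lesssim S^{-p-\tau}\int(A_su(t_0))^{p+\tau}.$$
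Hölder's inequality now gives $\mathcal N_{k,p}(1_Zu(t_0))\lesssim S^{-\tau}\mathcal N_{k,p+\tau}(u(t_0))$.

Average over $t_0\in I$, sum over $I$, and apply (5.1) at the exponent $p+\tau$. By (5.2), the contribution is
$$\lessapprox k^\alpha S^{-\tau}(K/k)^{\alpha(p+\tau)}m+1\lesssim K^{\alpha-\tau\sigma/2}m .$$
All four regions give a power saving. ∎

### 5.2. No growth for heavily overlapping packets

**Proposition 5.3.** *Fix $1<p<3/2$ and $\varepsilon_0>0$. Suppose $N^{\varepsilon_0}\le k\le N$, $\mu^{p-1}\ge k^{25}$ and $h\ge N^{-10}$. Let $g$ have spectrum in $\square_{2N}$, with $\|g\|_2^2\le N^6$.*

*Let $\mathbb T$ be a set of pairs $(n,z)$, where $z\in\Lambda$, the times $n\in[-k,k-1]$ lie in one translate of $\mathbb Z$, and $|\langle U_ng,\varphi_z\rangle|^2\ge h$.*

*Suppose $\mathbb T$ is partitioned into groups $G$ of $\mu ab$ elements each, where $a\ge b\ge1$. Suppose each group has a common time $n_G$ and lies in a box $(y_G+E_G)\times(v_G+E_G)$, with $E_G$ of dimensions $a\times b$. Then*
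$$\mu^{p-1}h^p\,\#\mathbb T\lessapprox k\,\mathcal N_k(g).$$

*Proof.* A box contains $O((ab)^2)$ points of $\Lambda$. So $\mu\lesssim a^2$, and hence $a\ge k$.

*Cells.* Partition $\mathbb R^4$ into cubes of side $k^2$, called cells. Assign the element $(n,(y,v))$ to the cell containing $(y-nv,v)$. Each cell receives $O(k^9)$ elements.

Put $d_z=\langle g,\varphi_z\rangle$. For a set $\mathcal C$ of cells, let $g_{\mathcal C}$ be the sum of $d_z\varphi_z$ over $z\in\bigcup_{Q\in\mathcal C}3Q$. The inner product $\langle U_n\varphi_{y',v'},\varphi_{y,v}\rangle$ vanishes unless $|v-v'|\le3$. It decays rapidly in $|y-nv-y'|$ once this exceeds $Ck$. Therefore
$$|\langle U_ng_{\mathcal C},\varphi_z\rangle|^2\ge h/2\quad\text{whenever $(n,z)\in\mathbb T$ is assigned to a cell of }\mathcal C.\tag{5.3}$$
In particular, $\sum_{z\in3Q}|d_z|^2\ge h/2$ for every occupied cell $Q$.

*Directions.* If $b\le k$, let $\nu_G\in\mathbb R/\pi\mathbb Z$ be the direction of the long side of $E_G$. If $b>k$, put $\nu_G=0$ for all $G$. Let $\Theta_\nu$ be the centered $k\times1$ rectangle with direction $\nu$. In both cases, $\Theta_\nu\subset CE_G$ whenever $|\nu-\nu_G|\le3/k$.

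*Pruning.* Fix a maximal $1/k$-separated set of directions $\nu$. Initially every element survives. Perform the following operations for as long as either is possible.

1. Suppose a cell has survivors, and the directions of their groups are pairwise within $2/k$. Label the cell with a $\nu$ within $3/k$ of all these directions. Remove its survivors and put them in a set $\mathbb T_\nu$.
2. Suppose a group has survivors, but fewer than half of its elements survive. Discard its survivors.

Each cell is labeled at most once. At the end, each group is of one of two kinds. A *dead* group has no survivors, and at least half of its elements lie in $\bigcup\mathbb T_\nu$. In a *live* group, at least half of the elements survive.

*Case 1: at least half of the groups are dead.* Then $\sum_\nu\#\mathbb T_\nu\ge\#\mathbb T/4$. Let $g_\nu=g_{\mathcal C}$, where $\mathcal C$ is the set of cells labeled $\nu$. Each $z$ is used in $O(1)$ of the $g_\nu$. So (3.1) gives $\sum_\nu Ag_\nu\lesssim|g|^2*w$, and therefore
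$$\sum_\nu\mathcal N_k(g_\nu)\lesssim\mathcal N_k(g).\tag{5.4}$$

Fix $\varepsilon>0$. Let $X_\nu$ be the union, over groups meeting $\mathbb T_\nu$, of the planks
$$\{(x,t):n_G\le t\le n_G+1,\ x\in y_G+(t-n_G)v_G+N^\varepsilon E_G\}.$$
Put $X_\nu'=X_\nu+(\Theta_\nu\times\{0\})$. Each group is used for $O(1)$ values of $\nu$, and for these $\Theta_\nu\subset CE_G$. Hence $\sum_\nu|X_\nu'|\lesssim N^{2\varepsilon}\#\mathbb T/\mu$.

Apply (3.2) to $U_ng_\nu$ at time $t-n\in[0,1]$, integrate in $t$, and sum in $n$. The tail term is negligible, so (5.3) gives
$$h\,\#\mathbb T_\nu\lesssim\int_{X_\nu}|U_tg_\nu|^2\le\int_{X_\nu'}|U_tg_\nu|^2*k^{-1}1_{\Theta_\nu}.$$
Sum in $\nu$, and use Hölder's inequality, Proposition 4.3 and (5.4):
$$h\,\#\mathbb T\lessapprox\big(N^{2\varepsilon}\#\mathbb T/\mu\big)^{1-1/p}\big(k\,\mathcal N_k(g)\big)^{1/p}.$$
Since $\varepsilon$ is arbitrary, this is the desired bound.

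*Case 2: at least half of the groups are live.* Call a cell live if it has survivors. Say that $G$ *meets* a cell if a survivor of $G$ is assigned to it. There are $\gtrsim k^{-9}\#\mathbb T$ live cells. Each is met by two groups whose directions differ by more than $2/k$. In particular, $b\le k$.

Each live group $G$ meets $\gtrsim L:=\mu ak^{-9}$ cells. Its points $(y-nv,v)$ lie in a translate of $(k+1)E_G\times E_G$. So these cells lie in a set of diameter $O(ka)$, and in a product of two strips of width $O(k^2)$ and direction $\nu_G$. Two such strips at angle greater than $1/k$ intersect in area $O(k^5)$. Consequently two groups at angle greater than $1/k$ share $O(k^2)$ cells.

Fix a live cell and a group $G$ meeting it. Every cell met by $G$ is also met by a group at angle greater than $1/k$ from $G$. This produces $\gtrsim Lk^{-2}$ distinct live groups. Each meets $\gtrsim L$ cells, and each cell is met by $O(k^9)$ groups. So every live cell has
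$$\gtrsim L^2k^{-11}=\mu^2a^2k^{-29}$$
live cells within distance $C_1ka$, measured between centers.

Take a maximal $3C_1ka$-separated family of live cells, and assign each live cell to a nearest member. The resulting clusters have diameter $O(ka)$ and cardinalities $n_i\gtrsim\mu^2a^2k^{-29}$.

Let $\Phi=\sum_{Q\text{ live}}1_{\pi Q}$, where $\pi(y,v)=y$. Hölder's inequality on each cluster gives
$$\int\Phi^p\gtrsim\sum_i(n_ik^4)^p(ka)^{2-2p}\gtrsim k^{4p}(\mu^2k^{-31})^{p-1}k^{-9}\#\mathbb T\ge k^{4p-25}\mu^{2p-2}\#\mathbb T .$$
On the other hand, (5.3) and (3.1) give $h\Phi\lesssim k^4\,|g|^2*w_{(k^2,k^2)}$. So $h^p\int\Phi^p\lesssim k^{4p}\mathcal N_k(g)$ by (F1). Since $\mu^{p-1}\ge k^{25}$, the proposition follows. ∎

### 5.3. Proof of Theorem 5.1

Suppose $\alpha$ is differentiable at $p\in(1,3/2)$ and $\alpha:=\alpha(p)>0$. Take $c\le\min(\alpha,1)$ from Proposition 5.2, and put $c'=\min(c/2,\alpha c/50)$. We claim that every $K$-atom $f$ of mass $m$ with spectrum in $\square_{2N}$ satisfies
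$$\int_{-K}^K\!\int(AU_tf)^p\lessapprox K^{1+\alpha-c'}m.\tag{5.5}$$
By Lemma 3.1, this contradicts the minimality of $\alpha$.

If $K\le N^{\varepsilon_1}$, the definition of $\alpha$ gives (5.5) with an extra loss of at most $N^{\varepsilon_1}$. So it suffices to treat $K\ge N^{\varepsilon_1}$ for each fixed $\varepsilon_1>0$.

Put $c_{n,z}=\langle U_nf,\varphi_z\rangle$ for integers $-K\le n<K$. By (3.1) and Minkowski's inequality, the left side of (5.5) is
$$\lesssim\sum_n\int\Big(\sum_z|c_{n,z}|^21_{T_z}\Big)^p .$$
The terms with $|c_{n,z}|^2<N^{-10}$ sum to at most $1$ pointwise, so they contribute $O(Km)$. Sort the others by $h\le|c_{n,z}|^2<2h$, with $h$ dyadic. For each $n$ and $h$ there are at most $N^{16}$ of them.

Fix $n$ and $h$, and let $\mu$ decrease through the powers of two from $N^{16}$ to $1$. While some $a\times b$ box contains at least $\mu ab$ remaining points, remove exactly $\mu ab$ of them as a group. Eventually every point is removed. At the start of stage $\mu$, every box contains at most $2\mu|E|$ remaining points.

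Collecting over $n$, we obtain $O(\log^4N)$ classes $\mathbb T=\mathbb T(h,\mu,a,b)$. By Lemma 4.4, each contributes $\lessapprox\mu^{p-1}h^p\#\mathbb T$. Choose $k\sim K^{c/50}$.

*Suppose $\mu^{p-1}<k^{25}$.* Let $f_\xi=\overline{\hat\varphi}(D-\xi)f$, so that $|c_{n,z}|=|U_nf_\xi(y)|$. Since $f_\xi$ has spectrum in $\xi+\square_1$, we have $\sum_y|U_nf_\xi(y)|^{2p}\lesssim\|U_tf_\xi\|_{2p}^{2p}$ for $|t-n|\le1$. Proposition 5.2 and (F3) give
$$h^p\#\mathbb T\lesssim\sum_\xi\int_{-K}^K\!\int|U_tf_\xi|^{2p}\lesssim K^{1+\alpha-c}\sum_\xi\mathcal N_K(f_\xi)\lessapprox K^{1+\alpha-c}m .$$
As $\mu^{p-1}\lesssim K^{c/2}$, this class satisfies (5.5).

*Suppose $\mu^{p-1}\ge k^{25}$.* Partition $[-K,K)$ into intervals $I$ of length $k$. For $t_0\in I$, apply Proposition 5.3 to $g=U_{t_0}f$ and the groups with $n\in I$, with times shifted by $t_0$. Average over $t_0\in I$, sum over $I$, and use (5.1):
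$$\mu^{p-1}h^p\#\mathbb T\lessapprox\int_{-K}^K\mathcal N_k(U_{t_0}f)\,dt_0\lessapprox K(K/k)^\alpha m .$$
This proves (5.5).

So $\alpha$ vanishes wherever it is differentiable. Being convex, it vanishes on $[1,3/2)$. Finally, atoms satisfy $AU_tf\le m\le N^6$. Letting $p\uparrow3/2$ and applying Lemma 3.1 gives the case $p=3/2$. ∎

**Proof of Theorem 2.** If $f$ has spectrum in $\square_1$, then Theorem 5.1, (F1) and (F2) give
$$\frac1K\int_{-K}^K\|U_tf\|_3^3\,dt\lesssim_\varepsilon K^\varepsilon\|f\|_3^3.$$
Rescale parabolically, rotate by $\pi/4$, and sum over Littlewood–Paley pieces. ∎

## 6. The hyperboloid

From now on the density exponent is $3/2$. For functions on $\mathbb R^3$, the operator $A_s$ acts in the first two variables.

**Lemma 6.1.** *Let $K\le N$. Let $F_j$ be finitely many Schwartz functions on $\mathbb R^3$. Suppose the spectrum of $F_j$ lies in a translate of*
$$\{(\xi,\tau):|\xi|\lesssim1,\ |\tau-\lambda_j\cdot\xi-\xi_1\xi_2|\lesssim1/K\},\qquad|\lambda_j|\lesssim N .$$
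*Then*
$$\int\Big(\sum_j|F_j|^2\Big)^{3/2}\lessapprox\sum_{l\in\mathcal D(K)}\int\Big(\sum_jA_lF_j\Big)^{3/2}.$$

*Proof.* Modulating $F_j$ changes neither side. So we may assume that its spectrum lies in $\{|\xi|\lesssim N,\ |\tau-\xi_1\xi_2|\lesssim1/K\}$. For a suitable Schwartz function $\psi$,
$$F_j(t)=\int K^{-1}\psi(t'/K)\,U_{t'}F_j(t-t')\,dt' .$$
Use the norm $\|(g_j)\|=\|\sum_jAg_j\|_{3/2}^{1/2}$. By (F2) and Jensen's inequality, the left side of the lemma is
$$\lesssim\int\|F(t)\|^3dt\lesssim\iint K^{-1}|\psi(t'/K)|\,\|U_{t'}F(t)\|^3\,dt'\,dt .$$
On $|t'|\le2^iK$, apply the $\ell^2$-valued form of Theorem 5.1 with parameters $2^iK$ and $C2^iN$. Each pair in $\mathcal D(2^iK)$ dominates a pair in $\mathcal D(K)$. So (F1) and the decay of $\psi$ let us sum over $i\ge0$. ∎

For $0\le\kappa\le1/4$, parametrize the quadric $X_1X_2=X_3(1+\kappa X_3)$ by its rulings:
$$X(\eta)=X^\kappa(\eta)=\frac{(\eta_1,\eta_2,\eta_1\eta_2)}{1-\kappa\eta_1\eta_2},\qquad E_\kappa f(x)=\int_{\square_1}e(x\cdot X(\eta))f(\eta)\,d\eta .$$
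With $\Delta=X(\eta)-X(\eta^0)$, direct calculation gives
$$(1+\kappa\eta_1^0\eta_2^0)\Delta_3-\eta_2^0\Delta_1-\eta_1^0\Delta_2=\frac{(\eta_1-\eta_1^0)(\eta_2-\eta_2^0)}{1-\kappa\eta_1\eta_2}.\tag{6.1}$$

**Proposition 6.2.** *Uniformly in $\kappa\in[0,1/4]$, we have $\|E_\kappa f\|_{L^3(B_R)}\lesssim_\varepsilon R^\varepsilon\|f\|_3$.*

*Proof.* Fix an integer $n$. We may take $R=N=K^n$ with $K$ large, and $B_R$ centered at $0$. Constants may depend on $n$. In Steps 1–3 we assume $\kappa\le K^{-2}$.

Let $\psi$ be a Schwartz function on $\mathbb R^3$ with spectrum in the unit ball and $|\psi|\ge1$ on the unit ball. For a dyadic pair $s$, let $\mathcal P_s$ be the dyadic partition of $\square_1$ into $s_1^{-1}\times s_2^{-1}$ rectangles. Put
$$F_\omega=\psi(\cdot/R)E_\kappa(f1_\omega),\qquad\mathcal S(s)=\int\Big(\sum_{\omega\in\mathcal P_s}|F_\omega|^2\Big)^{3/2}.$$
In Steps 1 and 2 we prove
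$$\mathcal S(s)\lessapprox\sum_{l\in\mathcal D(K)}\mathcal S(l_1s_1,l_2s_2)\qquad\text{if }Ks_1s_2\le R.\tag{6.2}$$

By symmetry, assume $s_1\le s_2$. Put $\theta=\min(1,Ks_1/s_2)$. Partition $[-1,1]$ into intervals $J$ of length $\theta$ with centers $b_J$. Let $g_J$ be the sum of $|F_\omega|^2$ over $\omega\in\mathcal P_s$ with $\omega\subset\mathbb R\times J$.

*Step 1: separating the intervals $J$.* We claim that
$$\mathcal S(s)\lessapprox\mathcal S(Ks_1,s_2)+\sum_J\int g_J^{3/2}.\tag{6.3}$$
This is trivial if $\theta=1$, so assume $\theta=Ks_1/s_2$. On $\omega$, with center $\eta^0$, we have $X_3-\eta_2^0X_1=(\eta_2-\eta_2^0)X_1=O(1/s_2)$. So the spectrum of $g_J$ lies in
$$\{\zeta:|\zeta_1|\lesssim1/s_1,\ |\zeta_3-b_J\zeta_1|\lesssim1/s_2+\theta|\zeta_1|\}.$$
Decompose $\sum_Jg_J$ smoothly into a low part, where $|\zeta_1|\lesssim1/(Ks_1)$, and $O(\log K)$ parts where $|\zeta_1|\sim\lambda\gtrsim1/(Ks_1)$.

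For the low part, split $\omega$ into $K$ rectangles $\omega'\in\mathcal P_{(Ks_1,s_2)}$. Since $\partial_1X_1\sim1$ and $\partial_2X_1=O(\kappa)$, the $\zeta_1$-spectra of the $F_{\omega'}$ lie in boundedly overlapping intervals of length $\sim1/(Ks_1)$. The one-variable form of (F3) and Minkowski's inequality bound this contribution by $O(\mathcal S(Ks_1,s_2))$.

For the other parts, $1/s_2\lesssim\theta\lambda$. So the $\lambda$-part of $g_J$ equals $m_J(D)g_J$, where $m_J$ is a bump in the two variables $\zeta_1$ and $\zeta_3-b_J\zeta_1$, adapted to
$$\{|\zeta_1|\sim\lambda,\ |\zeta_3-b_J\zeta_1|\lesssim\theta\lambda\}.$$
These multipliers are uniformly bounded on $L^1$, and their supports have bounded overlap in $J$. Interpolation between $\ell^1L^1\to L^1$ and $\ell^2L^2\to L^2$ gives
$$\Big\|\sum_Jm_J(D)g_J\Big\|_{3/2}^{3/2}\lesssim\sum_J\|g_J\|_{3/2}^{3/2}.$$
This proves (6.3).

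*Step 2: one interval $J$.* Define the linear map
$$\mathcal L\zeta=\big(s_1\zeta_1,\ s_2(\zeta_2-\kappa b_J^2\zeta_1),\ s_1s_2\zeta_3\big).$$
For $\eta\in\omega\subset\mathbb R\times J$, put $(\xi,\tau)=\mathcal L\Delta$ and $d_i=s_i(\eta_i-\eta_i^0)$. We have $\partial_iX_j=\delta_{ij}+O(\kappa)$ for $i,j\le2$, and
$$\partial_1(X_2-\kappa b_J^2X_1)=\frac{\kappa(\eta_2^2-b_J^2)}{(1-\kappa\eta_1\eta_2)^2}=O(\kappa\theta).$$
Since $\kappa\theta s_2/s_1\le1/K$, it follows that $\xi=d+O(1/K)$. By (6.1),
$$\tau-\lambda_\omega\cdot\xi=\xi_1\xi_2+O(1/K)$$
for some $\lambda_\omega$ with $|\lambda_\omega|\lesssim R$. The left side is $s_1s_2$ times a bounded linear form in $\Delta$. So perturbing $\Delta$ by $O(1/R)$ changes both it and $\xi$ by $O(1/K)$.

Lemma 6.1 therefore applies to the functions $F_\omega\circ\mathcal L^{T}$. Fix $l\in\mathcal D(K)$, and split $\omega$ into rectangles $\omega'\in\mathcal P_{(l_1s_1,l_2s_2)}$. Their $\xi$-spectra lie within $O(1/K)$ of distinct rectangles of an $l_1^{-1}\times l_2^{-1}$ grid. Apply (F3), remove the common weight $w_l$ by Minkowski's inequality, and undo $\mathcal L$. This gives
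$$\int g_J^{3/2}\lessapprox\sum_{l\in\mathcal D(K)}\int\Big(\sum_{\omega'\subset\mathbb R\times J}|F_{\omega'}|^2\Big)^{3/2}.$$
Summing in $J$ and using (6.3) proves (6.2).

*Step 3: the final scale.* Iterating (6.2) $n$ times from $s=(1,1)$ gives
$$\|E_\kappa f\|_{L^3(B_R)}^3\lessapprox\max_{s\in\mathcal D(R)}\mathcal S(s).$$
Fix $s\in\mathcal D(R)$. Let $\mathbf n(\eta)$ be the unit normal at $X(\eta)$; this map is uniformly bi-Lipschitz. By (6.1), for every $\eta\in\omega$ the spectrum of $|F_\omega|^2$ lies in $\{|\zeta|\lesssim1,\ |\zeta\cdot\mathbf n(\eta)|\lesssim1/R\}$.

For $G\ge0$, let $\mathcal KG(\mathbf n)$ be the supremum of the averages of $G$ over $1\times1\times R$ tubes parallel to $\mathbf n$. Then $\int|F_\omega|^2G\lesssim\|F_\omega\|_2^2\,\mathcal KG(\mathbf n(\eta))$ for every $\eta\in\omega$. Plancherel gives $\|F_\omega\|_2^2\lesssim R\int_\omega|f|^2$. By (B) and scaling, $\|\mathcal KG\|_{L^3(S^2)}\lessapprox R^{-1}\|G\|_3$. Hence
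$$\int\sum_\omega|F_\omega|^2G\lesssim R\int|f(\eta)|^2\,\mathcal KG(\mathbf n(\eta))\,d\eta\lessapprox\|f\|_3^2\|G\|_3 .$$
By duality, $\mathcal S(s)\lessapprox\|f\|_3^3$.

*Step 4: general $\kappa$.* For $a\in\square_1$, substitute
$$\eta_1=\frac{a_1+\eta_1'}{1+\kappa a_2\eta_1'},\qquad\eta_2=\frac{a_2+\eta_2'}{1+\kappa a_1\eta_2'} .$$
Then
$$1-\kappa\eta_1\eta_2=\frac{(1-\kappa a_1a_2)(1-\kappa\eta_1'\eta_2')}{(1+\kappa a_2\eta_1')(1+\kappa a_1\eta_2')}.$$
Since $(1-\kappa\eta_1'\eta_2')^{-1}=1+\kappa X_3(\eta')$, the point $X(\eta)$ is an affine function of $X(\eta')$ with bounded coefficients. The inverse is the same map with $-a$ in place of $a$. Also
$$X^\kappa(\eta'/K)=\operatorname{diag}(K^{-1},K^{-1},K^{-2})\,X^{\kappa/K^2}(\eta').$$
Cover $\square_1$ by $O(K^2)$ images of $\square_{1/K}$ under these substitutions. Each piece reduces to the case already treated, with a total loss of $K^{O(1)}=R^{O(1/n)}$. Since $n$ is arbitrary, the proposition follows. ∎

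**Proof of Theorem 1.** Put $\kappa=r^2/4$ and $X=(\xi_1+\xi_2,\ \xi_1-\xi_2,\ 2\phi_r(\xi))$. Then $X_1X_2=X_3(1+\kappa X_3)$, and $X=X^\kappa(\eta)$ with $\eta_i=X_i/(1+\kappa X_3)$. This maps $\Omega$ into the interior of $\square_1$ with Jacobian $\sim1$, uniformly in $r$. So Proposition 6.2 gives the local $L^3$ estimate.

We now use Tao's $\varepsilon$-removal theorem ([T]; see [K, Theorem 5.3], used in the same way in [B]). For a compact surface with nonvanishing Gaussian curvature, it states that local $L^3\to L^3$ bounds with every loss $R^\varepsilon$ imply global $L^q\to L^q$ bounds for all $q>3$. Its constants depend only on the local bounds and on the smoothness and Fourier decay of the surface measure. These are uniform in $r$.

Interpolation with the trivial $L^1\to L^\infty$ bound, together with Hölder's inequality on $\Omega$, gives all $q>3$ and $p>(q/2)'$. ∎

**Proof of Corollary 3.** (a) A compact piece of either quadric is covered by finitely many affine images of the patches in Theorem 1. For analytic hyperbolic surfaces, [CS, Theorem 1.2] upgrades the estimates for $q>q_0$, $p>(q/2)'$ to $q>q_0$, $p=(q/2)'$. For the hyperboloid, see also [BOS, Remark 5.2]. Let $q_0\downarrow3$. Necessity is classical: $q>3$ follows from stationary phase, and $p\ge(q/2)'$ from Knapp's example.

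(b) Suppose the local $L^{(q_0/2)'}\to L^{q_0}$ estimate holds for some $3<q_0<10/3$. By [BOS, Theorem 1.1], the global estimate then holds when $q_0<q\le10/3$, $(q/2)'\le p\le q$ and
$$\frac1p>\frac25\cdot\frac{1/q-3/10}{1/q_0-3/10}+\frac1{10}.$$
Use (a) and let $q_0\downarrow3$. ∎
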